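\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Self-similar Euler flow with vorticity\\ for an open set of Riemann data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Riemann problem for the isentropic Euler equations with $1<\gamma\le 5/3$. We prove that every datum that is constant along rays and $C^3$-close, as a function of the angle, to a uniform radial inflow of arbitrary strength has a self-similar entropy solution of locally bounded variation. Neither symmetry nor irrotationality is assumed. The solution has one closed shock. It surrounds a subsonic region in which the vorticity may be unbounded and the density may vanish on a null set.
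\end{abstract}

\section{Introduction}

If the initial state of a gas is constant along rays from the origin, one expects the flow to depend only on $\xi=x/t$. Finding this flow is the Riemann problem. In one dimension it can be solved for all nearly constant data, and the existence theory of Glimm \cite{G} is built from its solutions.

In two dimensions the picture rests largely on conjecture and computation (see \cite{ZZ1,LL,Z}). Solutions of the Euler equations have been constructed when symmetry reduces the problem to ordinary differential equations \cite{ZZ2,Z}, and when the flow stays supersonic in the $\xi$-plane, as in strong expansions \cite{LZ}. The main existence theorems with a curved shock bounding a subsonic region \cite{CF,EL} are for potential flow.

The obstacle for the Euler equations is vorticity. It is created at the shock and grows without bound as the particles approach the points where the velocity equals $\xi$. Serre \cite{S} observed that it cannot in general be square integrable. Chen, Feldman and Xiang \cite{CFX} proved for several classical problems that the velocity of a solution, if one exists, is in general not in $H^1$. Axisymmetric examples show that swirl can also create a vacuum \cite{ZZ2,Z}. Thus a small change of the data need not be a small change of the solution in any norm that controls the type of the equations.

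This raises the question of the function space. Convex integration gives many bounded solutions of some Riemann problems \cite{CDK}, but it does not control their variation, and by a theorem of Rauch \cite{Ra} there is no general $BV$ estimate in several dimensions. On the other hand, Elling and Roberts \cite{ER} and Roberts \cite{Ro} showed under natural hypotheses that flows which are both steady and self-similar are $BV$. It is natural to ask whether the unsteady Riemann problem can be solved in $BV$.

We show that it can, for an open set of data. Let the gas be isentropic with $1<\gamma\le5/3$, and let it initially move toward the origin with constant density and constant speed. This is Noh's problem \cite{N}, with positive pressure. \emph{Every Riemann datum sufficiently close to this one in $C^3(S^1)$ has a self-similar $BV_{\rm loc}$ entropy solution, whose variation behind the shock is at most a constant times the size of the perturbation} (Theorem \ref{main}). The inflow speed is arbitrary, so these data include some arbitrarily close to a constant state and some with arbitrarily strong shocks. We know of no published result that solves the Riemann problem for the Euler equations in $BV$ for an open set of data with a subsonic region. We do not prove uniqueness, and we do not treat data with jumps in the angle or the non-isentropic system.

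The main point is to bound the Mach number near the stagnation points, whose number and nature are unknown. In Crocco's variables \cite{Cr} the velocity satisfies an elliptic system whose leading coefficients do not involve the density. The vorticity lies in weak $L^2$, which just fails to give a bounded velocity. However, it is also transported. Where the velocity is large compared with its oscillation, the vorticity is spread along nearly straight lines and cannot concentrate at a point. This removes the logarithmic loss (Theorem \ref{osc}).

There are related results for incompressible flow, where the equations do not change type. Self-similar solutions with singular vorticity were constructed by perturbation in \cite{E,SWZ}, and for large data in \cite{Ch,HQSZ}. The linear stability of Noh's solution is studied in \cite{V,HV}.

Sections 2--5 describe the radial solution, the flow ahead of the shock, the change of variables and the jump conditions. Section 6 shows that the linearized problem has no kernel, and Section 7 proves the oscillation estimate. Sections 8 and 9 solve an approximate problem by degree theory and pass to the limit. Section 10 shows that for data with swirl the solution is not classical.

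\section{Preliminaries}

The isentropic Euler equations are
\begin{alignat}{1}
\rho_t+\dv(\rho v)=0,\qquad (\rho v)_t+\dv(\rho v\otimes v)+\nabla p=0,\qquad p=\rho^\gamma/\gamma. \label{euler}
\end{alignat}
Throughout, $n:=2/(\gamma-1)\ge3$. The sound speed is $c=\rho^{1/n}$ and the enthalpy is $h=nc^2/2$. An \emph{entropy solution} is a bounded weak solution $U=(\rho,v)$ with $\rho\ge0$ and
\begin{alignat}{1}
\big(\tfrac12\rho|v|^2+\rho h-p\big)_t+\dv\big(\rho v(\tfrac12|v|^2+h)\big)\le0. \label{energy}
\end{alignat}
A \emph{Riemann datum} is a function $U_0(\theta)$ of the polar angle.

We write $r=|\xi|$, and $e_r,e_\theta$ for the polar frame. Also $y^\perp=(-y_2,y_1)$, $y\times z=y^\perp\cdot z$ and $\curl w=\partial_1w_2-\partial_2w_1$. For a self-similar flow $U(\xi)$ put
\begin{alignat*}{1}
w=v-\xi,\qquad \omega=\curl w,\qquad B=\tfrac12|w|^2+h.
\end{alignat*}
The flow is \emph{subsonic} where $|w|<c$. Equations \eqref{euler} become
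\begin{alignat}{1}
\dv(\rho w)+2\rho=0,\qquad \dv(\rho w\otimes w)+\nabla p+3\rho w=0. \label{cons}
\end{alignat}
Where $h,w\in L^\infty\cap W^{1,1}$ and $\rho>0$ almost everywhere, the chain rule shows that \eqref{cons} is equivalent to
\begin{alignat}{1}
\dv(\rho w)+2\rho=0,\qquad \nabla B+w+\omega w^\perp=0, \label{lamb}
\end{alignat}
and that it implies equality in \eqref{energy}. Across a shock, \eqref{energy} holds if the gas is compressed.

We denote by $D_r$ the disc of radius $r$ about the origin. We write $\|\cdot\|_q$ for the $L^q$ norm, $\|\cdot\|_*$ for a norm on weak $L^2$, and $|\cdot|_{k,\alpha}$ for the $C^{k,\alpha}$ norm, with $\alpha=1/5$ throughout. On a disc of radius $r$, with $\langle u\rangle$ the mean of $u$,
\begin{alignat}{1}
\|f\|_{3/2}\le Cr^{1/3}\|f\|_*,\qquad \|f(u-\langle u\rangle)\|_{3/2}\le C\|f\|_*\|\nabla u\|_{3/2}. \label{lorentz}
\end{alignat}
The second estimate is H\"older's inequality in Lorentz spaces combined with the embedding $W^{1,3/2}\subset L^{6,3/2}$ (see \cite{O}). The first shows that $\|\nabla u\|_*$ controls the $BMO$ seminorm of $u$. We use the $L^q$ and Schauder estimates for linear elliptic problems freely \cite{ADN,GT}.

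\section{Radial flow and the supersonic region}

Fix $\rho_0>0$ and $q_0>0$, and let $\bar U_0=(\rho_0,-q_0e_r)$. The solution for this datum is known (see \cite{Z}). We include the short proof, since we need the inequality \eqref{kappa} below.

\begin{lemma}\label{radial}
There are $0\le r_*<\sigma$ and a smooth radial solution $\bar U^+=(\rho(r),u(r)e_r)$ on $r>r_*$, tending to $\bar U_0$ at infinity, with $u<0$ and $W:=r-u>c$. At $r=\sigma$ it is joined by a compressive shock to a constant state $(\rho_1,0)$, and $\sigma W(\sigma)<p'(\rho_1)$.
\end{lemma}
\begin{proof}
The radial equations are
\begin{alignat*}{1}
u'=\frac{c^2u}{r(W^2-c^2)},\qquad \rho'=\frac{\rho uW}{r(W^2-c^2)}.
\end{alignat*}
They are regular at infinity in the variable $1/r$. Let $]r_*,\infty[$, with $r_*\ge0$, be the maximal interval on which $W>c$. There $u$, $u'$ and $c'$ are negative. Hence $u$ and $c$ have finite limits at $r_*$, and either $r_*=0$ or $W=c$ at $r_*$.

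In the second case $u(r_*)<0$. Suppose not, and put $y=r-r_*$. Then $W-c\ge y+|u|$, and $c^2/(r(W+c))\to1/2$ as $y\to0$. So for small $y$
\begin{alignat*}{1}
|u|'\le\frac23\,\frac{|u|}{y+|u|}.
\end{alignat*}
This gives $|u|\le y$, and also shows that the positive function $|u|y^{-2/3}$ is nonincreasing. These are incompatible as $y\to0$.

A shock at radius $r$ brings the gas to rest exactly when
\begin{alignat*}{1}
rW=\frac{p(\rho_1)-p(\rho)}{\rho_1-\rho},\qquad\text{where }\rho_1:=\rho W/r>\rho .
\end{alignat*}
The right side lies between $c^2$ and $p'(\rho_1)$. For large $r$ the left side is the greater. Near $r_*$ we have $rW<c^2$ in both cases. So equality holds at some $\sigma>r_*$.
\end{proof}

By scaling we assume $\rho_1=1$, so that $c=1$ behind the shock. Let $\kappa=1/\rho(\sigma)>1$ be the compression ratio. Then $W(\sigma)=\kappa\sigma$ and
\begin{alignat}{1}
\kappa\sigma^2<1. \label{kappa}
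\end{alignat}
In particular $\sigma<1$. We write $D=D_\sigma$. Constants $C$ may depend on this radial solution. From now on $U_0$ is a Riemann datum with $\|U_0-\bar U_0\|_{C^3(S^1)}\le\eps$.

\begin{lemma}\label{outer}
Fix $r_1\in\,]r_*,\sigma[$. For small $\eps$ there is a solution $U^+$ of \eqref{cons} on $r\ge r_1$ that tends to $U_0$ at infinity. As a function of $(1/r,\theta)$ it differs from $\bar U^+$ by at most $C\eps$ in $C^2$.
\end{lemma}
\begin{proof}
Write \eqref{euler} in symmetric form, and let $A_0,A_r,A_\theta$ be the coefficients of the derivatives in time and in the directions $e_r,e_\theta$. For functions of $z=t/|x|$ and $\theta$ the system is
\begin{alignat*}{1}
(A_0-zA_r)U_z+A_\theta U_\theta=0,\qquad U|_{z=0}=U_0 .
\end{alignat*}
The matrix $A_0-zA_r$ is positive definite when $r-v\cdot e_r>c$. So near $\bar U^+$ this is a symmetric hyperbolic system on the circle, with time $z\in[0,1/r_1]$. The $H^3$ energy estimate for $U-\bar U^+$ and the continuation principle \cite[Chapter 2]{M} give a solution on this interval with $\|U-\bar U^+\|_{H^3(S^1)}\le C\eps$. The equation then bounds the $z$-derivatives.
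\end{proof}

\section{The equations in terms of Crocco's variables}

Behind the shock we use the variables
\begin{alignat*}{1}
L=\tfrac12\log B,\quad m=e^{-L}w,\quad \mu=\tfrac12|m|^2,\quad R=(1-\mu)^{n/2},\quad X=Rm.
\end{alignat*}
The flow is subsonic when $\mu<1/(n+1)$. On this disc the map $m\mapsto X$ is invertible, and $Dm(X)$ is symmetric and positive definite. We regard $m,\mu,R$ as functions of $X$, which will always lie in a fixed compact part of the subsonic range. The physical variables are
\begin{alignat}{1}
w=e^Lm,\qquad h=e^{2L}(1-\mu),\qquad \rho=(2/n)^{n/2}e^{nL}R. \label{phys}
\end{alignat}

\begin{lemma}\label{crocco}
Let $X,L\in W^{1,1}$, with $L$ bounded above, and put $\tau=e^{-L}$. Then \eqref{lamb} holds if and only if, for some function $f$,
\begin{alignat}{1}
2\nabla L+\tau m+fX^\perp&=0,\label{c1}\\
\curl m&=(1-\mu)Rf,\label{c2}\\
\dv X&=-\tau R\big(2-(n+1)\mu\big).\label{c3}
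\end{alignat}
\end{lemma}
\begin{proof}
With $\omega=e^LRf$, the second equation of \eqref{lamb} is \eqref{c1}. From \eqref{c1} we get $\nabla L\times m=\mu Rf$ and $X\cdot\nabla L=-\tau R\mu$. Since $\curl w=e^L(\curl m+\nabla L\times m)$, the relation $\omega=e^LRf$ is then equivalent to \eqref{c2}. The mass equation reads $\dv X+(n+1)X\cdot\nabla L+2\tau R=0$, which is \eqref{c3}.
\end{proof}

Bars denote the state at rest, $\rho=1$ and $w=-\xi$. It is smooth and subsonic on $D_1$, with $\bar f=0$ and $\bar L<L_*:=\log(n+1)$.

We will first solve a relaxed system. Fix a smooth function $T(L)>0$ that equals $e^{-L}$ for $L\le L_*$, is constant for large $L$, and satisfies $-T\le T'\le0$. Put
\begin{gather*}
a=TR\big(2-(n+1)\mu\big),\qquad d=R(T-n\mu T-\mu T'),\\
Z=2\nabla L+Tm+fX^\perp .
\end{gather*}
The relaxed system for $(X,L,f)$ is
\begin{alignat}{1}
&\dv X=-a,\qquad \curl m=(1-\mu)Rf,\qquad \dv Z=0, \label{ell}\\
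&\dv(fX)=(d-a)f. \label{vort}
\end{alignat}
Given the first equation, \eqref{vort} says $X\cdot\nabla f=df$. The coefficient $a\ge TR$ is bounded below by a positive constant, and
\begin{alignat}{1}
a-2d=R\mu\big((n-1)T+2T'\big)\ge(n-3)R\mu T\ge0. \label{sign}
\end{alignat}
This is the only place where $\gamma\le5/3$ is used. Since $\nabla L\times m=\frac12Z\times m+\mu Rf$, solutions of the relaxed system satisfy
\begin{alignat}{1}
\curl Z=T\curl m+T'\,\nabla L\times m+\dv(fX)=\tfrac12T'\,Z\times m. \label{defect}
\end{alignat}
The next lemma will allow us to recover \eqref{c1}.

\begin{lemma}\label{hopf}
Let $\Omega$ be a bounded, simply connected $C^2$ domain with outer normal $\nu$. Let $Z\in L^{3/2}(\Omega)$ and $V\in L^4(\Omega)$ be vector fields that are continuous near and up to $\partial\Omega$, with $\dv Z=0$ and $\curl Z=V\cdot Z$. If $Z\cdot\nu^\perp$ does not take both signs on $\partial\Omega$, then $Z=0$.
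\end{lemma}
\begin{proof}
Write $Z=\nabla^\perp\psi$, so that $\Delta\psi=V\cdot\nabla^\perp\psi$. Interior estimates put $\nabla\psi$ successively in $L^{12/5}_{\rm loc}$, $L^6_{\rm loc}$ and $C^0$. The strong maximum principle holds for drifts in $L^4$ \cite{St}. So if $\psi$ is not constant, its maximum and minimum are attained only on $\partial\Omega$. By Hopf's lemma, $\partial_\nu\psi=Z\cdot\nu^\perp$ is positive at the one and negative at the other.
\end{proof}

\section{Jump conditions}

For small $\eta\in C^{2,\alpha}(S^1)$ let $\Omega=\{r<\sigma+\eta(\theta)\}$, with boundary $\Sigma$ and outer normal $\nu$. The jump conditions on $\Sigma$ are
\begin{alignat*}{1}
[\rho w\cdot\nu]=0,\qquad [\rho(w\cdot\nu)^2+p]=0,\qquad [w\cdot\nu^\perp]=0.
\end{alignat*}
Since $\sigma\ne1$, near the radial solution they determine the inner state $(X_\Sigma,L_\Sigma)$ as a smooth function of $\xi$, $\nu$ and $U^+(\xi)$. The shock is compressive and $X_\Sigma\cdot\nu<0$. We define $f_\Sigma$ by the tangential part of \eqref{c1}:
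\begin{alignat}{1}
2\partial_{\nu^\perp}L_\Sigma+T(L_\Sigma)\,m(X_\Sigma)\cdot\nu^\perp+f_\Sigma\,X_\Sigma\cdot\nu=0. \label{fsigma}
\end{alignat}

We now linearize in $\eta$, with $U^+=\bar U^+$. Let the inner state be $\rho=1+\varrho$, $v=v_re_r+v_\theta e_\theta$. By \eqref{cons}, the radial flow satisfies $(\rho W)'=2/\kappa-1$ and $(\rho W^2+p)'=(3-\kappa)\sigma$ at $r=\sigma$. To first order the three conditions are therefore
\begin{gather*}
\sigma\varrho+\eta-v_r=(2/\kappa-1)\eta,\qquad
(1+\sigma^2)\varrho+2\sigma(\eta-v_r)=(3-\kappa)\sigma\eta,\\
v_\theta-\eta'=-\kappa\eta'.
\end{gather*}
With $\zeta=(1-1/\kappa)\eta$ and $\beta=\sqrt{1-\sigma^2}$ they give
\begin{alignat}{1}
\beta^2\varrho=(4-\kappa)\sigma\zeta,\qquad v_r=\sigma\varrho+2\zeta,\qquad v_\theta=-\kappa\zeta'. \label{linrh}
\end{alignat}
Consequently, as functions of $\theta$ on $\Sigma$,
\begin{alignat}{1}
\big((X_\Sigma-\bar X)\cdot e_r,\ (X_\Sigma-\bar X)\cdot e_\theta,\ L_\Sigma-\bar L,\ f_\Sigma\big)=G\eta+Q[\eta], \label{split}
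\end{alignat}
where
\begin{alignat*}{1}
G\eta=(c_1\eta,\ c_2\eta',\ c_3\eta,\ c_4\eta')
\end{alignat*}
with constants $c_i$, and $c_2=(1-\kappa)\bar R\bar\tau|_{r=\sigma}\ne0$. We measure the first three components of $Q$ in $C^{1,\alpha}$ and the last in $C^\alpha$. By Lemma \ref{outer} and Taylor's formula,
\begin{alignat}{1}
\|Q[\eta]\|\le C\big(\eps+|\eta|_{2,\alpha}^2\big). \label{Q}
\end{alignat}

Write $Y=X-\bar X$ and $\Lambda=L-\bar L$. Given $g=(g_1,\dots,g_4)$, we impose the boundary conditions
\begin{alignat}{1}
Y=g_1e_r+(g_2+k)e_\theta,\qquad \Lambda=g_3,\qquad f=g_4, \label{bc}
\end{alignat}
where $k\in\R$ is an extra unknown. The jump conditions hold when $g=G\eta+Q[\eta]$ and $k=0$.

\section{The linearized problem}

\begin{lemma}\label{linear}
Let $Y,\Lambda\in W^{1,3/2}(D)$ be $C^1$ near $\partial D$, let $f\in L^{3/2}(D)$ be continuous near $\partial D$, and let $\eta\in C^2$. Suppose they solve the linearization of \eqref{ell}, \eqref{vort} at $(\bar X,\bar L,0)$ in the sense of distributions, and satisfy \eqref{bc} on $\partial D$ with $g=G\eta$. Then $Y$, $\Lambda$, $f$, $\eta$ and $k$ vanish.
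\end{lemma}
\begin{proof}
Let $M=Dm(\bar X)$. The linearization of $Z$ is
\begin{alignat*}{1}
\dot Z=2\nabla\Lambda+\bar\tau MY-\bar\tau\Lambda\bar m+f\bar X^\perp .
\end{alignat*}
It is divergence free, and the computation \eqref{defect} gives $\curl\dot Z=-\frac12\bar\tau\dot Z\times\bar m$. By the linearization of \eqref{fsigma}, $\dot Z\cdot e_\theta=k\bar\tau\,e_\theta\cdot Me_\theta$ on $\partial D$. Lemma \ref{hopf} gives $\dot Z=0$, and so $k=0$.

Thus \eqref{c1}--\eqref{c3} hold to first order. The corresponding perturbations $\varrho,v\in W^{1,3/2}(D)$ of density and velocity satisfy \eqref{linrh} on $\partial D$, and
\begin{alignat*}{1}
\dv v=\xi\cdot\nabla\varrho,\qquad (\xi\cdot\nabla)v=\nabla\varrho\qquad\text{in }D.
\end{alignat*}
These equations imply
\begin{alignat}{1}
(1-r^2)\partial_r\varrho+v_r+\partial_\theta v_\theta=0,\qquad
\big(r\sqrt{1-r^2}\,\partial_r\big)^2\varrho+\partial_\theta^2\varrho=0. \label{buse}
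\end{alignat}
The second is Laplace's equation in Busemann's radial variable $y=r/(1+\sqrt{1-r^2})$, as in \cite{Li}. So the $\ell$-th Fourier coefficient of $\varrho$ is a multiple of $y^{|\ell|}$. Indeed, $y^{-|\ell|}$ is not in $W^{1,3/2}$ for $\ell\ne0$, and for $\ell=0$ a term $\log y$ would give $v_r\sim1/r$.

Now evaluate the first equation of \eqref{buse} at $r=\sigma$ and use \eqref{linrh}. With $b=\beta|\ell|$ we find
\begin{alignat*}{1}
\big(4b+4\sigma^2+2\beta^2+\kappa(b^2-b-\sigma^2)\big)\hat\zeta(\ell)=0.
\end{alignat*}
Either $b=0$ or $b\ge\beta\ge1-\sigma^2$, so $b^2-b\ge-\sigma^2b$. By \eqref{kappa} the factor in front of $\hat\zeta(\ell)$ is at least
\begin{alignat*}{1}
4b+2-\kappa\sigma^2(b+1)\ge3b+1>0 .
\end{alignat*}
Hence $\eta=0$, and $\varrho$ and $v$ vanish on $\partial D$. It follows that $\varrho=0$ in $D$. Then $v$ is constant along rays, so $v=0$. Finally $f=0$ by the curl equation.
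\end{proof}

\section{Oscillation near stagnation points}

A function with gradient in weak $L^2$ can grow like a logarithm. The following theorem says that this does not happen for a vector field that transports its own curl.

\begin{theorem}\label{osc}
Let $M$ be a constant symmetric matrix with eigenvalues in $[1/\Gamma,\Gamma]$. There are $\delta_1,C>0$, depending only on $\Gamma$, with the following property. Suppose that $X\in C^1(D_r;\R^2)$, $f\in C^0(D_r)$ and $a\in L^4(D_r)$ satisfy
\begin{gather*}
|\dv X|+|\curl(MX)|\le\delta_1|\nabla X|+|f|+|a|,\qquad \dv\big(|f|^{3/2}X\big)\le0,\\
\|\nabla X\|_*+\|f\|_*+r^{1/2}\|a\|_4\le H .
\end{gather*}
Then $X(0)$ differs from the mean of $X$ over $D_r$ by at most $CH$.
\end{theorem}
\begin{proof}
We may assume $H>0$. Let $\vartheta\in\,]0,1/4]$ and $r_i=\vartheta^ir$. Let $X_i$ be the mean of $X$ over $D_{r_i}$, and put
\begin{alignat*}{1}
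E_i=r_i^{-1/3}\|\nabla X\|_{L^{3/2}(D_{r_i})},\qquad F_i=r_i^{-1/3}\|f\|_{L^{3/2}(D_{r_i})}.
\end{alignat*}
By \eqref{lorentz}, $E_i+F_i\le CH$ for all $i$. To pass from $i$ to $i+1$ we rescale $D_{r_i}$ to the unit disc, multiplying $f$ and $a$ by $r_i$.

The operator $(\dv,\curl M)$ is elliptic with constant coefficients. By the Calder\'on--Zygmund theorem we can write $X=X'+X''$ on $D_1$, where $X'$ is in its kernel and
\begin{alignat*}{1}
\|\nabla X''\|_{3/2}\le C(\delta_1E_i+F_i+2^{-i}H).
\end{alignat*}
Interior estimates give $\sup_{D_{1/2}}|\nabla X'|\le C\|\nabla X'\|_{3/2}$. Therefore
\begin{alignat}{1}
E_{i+1}\le C(\vartheta+\vartheta^{-1/3}\delta_1)E_i+C\vartheta^{-1/3}(F_i+2^{-i}H). \label{Edecay}
\end{alignat}

Next suppose $X_i\ne0$, and choose the $\xi_1$-axis along $X_i$. Let $\phi=\phi_1(\xi_1)\phi_2(\xi_2)$. Here $\phi_1$ rises linearly from $0$ to $1$ on $[-1/2,-\vartheta]$, falls linearly to $0$ on $[-\vartheta,\vartheta]$, and vanishes elsewhere. The factor $\phi_2$ equals $1$ on $[-\vartheta,\vartheta]$ and falls linearly to $0$ at $\pm2\vartheta$. Then
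\begin{alignat*}{1}
-\partial_1\phi\ge\frac1{2\vartheta}\mathbf 1_{D_\vartheta}-4,\qquad |\nabla\phi|\le\frac2\vartheta .
\end{alignat*}
In the inequality $\int|f|^{3/2}X\cdot\nabla\phi\ge0$ write $X=X_i+(X-X_i)$. This gives
\begin{alignat*}{1}
\int_{D_\vartheta}|f|^{3/2}\le8\vartheta\int_{D_1}|f|^{3/2}+4\int_{D_1}|f|^{3/2}\,\frac{|X-X_i|}{|X_i|}.
\end{alignat*}
Apply $z\le\vartheta+\vartheta^{-1/2}z^{3/2}$ to the last quotient, and then use \eqref{lorentz}. We obtain
\begin{alignat}{1}
F_{i+1}\le C\vartheta^{1/3}F_i+C\vartheta^{-2/3}\frac{H}{|X_i|}E_i. \label{Fdecay}
\end{alignat}

Fix $\vartheta$, and then $\delta_1$, so small that \eqref{Edecay} and \eqref{Fdecay} read
\begin{alignat*}{1}
E_{i+1}\le\tfrac14E_i+C_0(F_i+2^{-i}H),\qquad F_{i+1}\le\tfrac14F_i+C_0\frac{H}{|X_i|}E_i.
\end{alignat*}
Call an index \emph{fast} if $|X_i|\ge16C_0^2H$, and \emph{slow} otherwise. For fast $i$,
\begin{alignat*}{1}
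E_{i+1}+4C_0F_{i+1}\le\tfrac12(E_i+4C_0F_i)+C_02^{-i}H.
\end{alignat*}
So the sum of $E_i$ over any run of consecutive fast indices is at most $CH$, whatever its length. Also $|X_{i+1}-X_i|\le CE_i\le CH$ for every $i$.

If all indices are fast, then $|X_i-X_0|\le CH$ for all $i$. Otherwise every $X_i$ is within $CH$ of the mean at the nearest slow index, and so $|X_i|\le CH$ for all $i$. Since $X_i\to X(0)$, the claim follows in both cases.
\end{proof}

\section{An approximate problem; uniform estimates}

We identify $\Omega$ with $D$ through the map $y\mapsto y+\chi_0(|y|)\eta(\theta)e_r$, where $\chi_0$ is smooth, vanishes on $[0,\sigma/2]$ and equals $1$ near $\sigma$. Norms are taken on $D$. Derivatives in the equations are with respect to $\xi$. On $D$ they become operators whose coefficients differ from the Euclidean ones by $O(|\eta|_{2,\alpha})$ in $C^{1,\alpha}$. The unknown is
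\begin{alignat*}{1}
x=(Y,\Lambda,\eta,k)\in\mathcal B:=C^{1,\alpha}(\bar D;\R^3)\times C^{2,\alpha}(S^1)\times\R .
\end{alignat*}
Let $\cO_\delta\subset\mathcal B$ be the open set where
\begin{alignat*}{1}
\|Y\|_\infty+\|\nabla\Lambda\|_*+|\eta|_{2,\alpha}<\delta .
\end{alignat*}
We assume that $\delta$ is small and $0<\eps\le\delta$.

Let $j\in\mathbb N$ and $\lambda\in[0,1]$. Let $J_j$ be a mollifier on the circle at scale $1/j$, and put
\begin{alignat*}{1}
g=G\eta+\lambda J_jQ[\eta].
\end{alignat*}
For $x\in\overline{\cO}_\delta$ the $C^1$ vector field $2X/a$ points into $\Omega$ along $\Sigma$. If its trajectory through $\xi$ came from $\Sigma$, let $\theta_0(\xi)$ be the angle at which it entered and $s(\xi)$ the time elapsed since. Otherwise put $s=\infty$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $]-\infty,0]$ and $\chi=0$ on $[1,\infty[$. Define
\begin{alignat}{1}
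f=\chi(s-j)\,g_4(\theta_0)\exp\int_0^s\frac{2d}{a}\,ds', \label{fdef}
\end{alignat}
where the integral is along the trajectory and $f=0$ where $s=\infty$. This is a $C^1$ function, equal to $g_4$ on $\Sigma$.

\emph{Problem $P(j,\lambda)$} is to find $x\in\overline{\cO}_\delta$ that satisfies \eqref{ell} and \eqref{bc} with this $f$. Constants in the next three lemmas do not depend on $j$ or $\lambda$.

\begin{lemma}\label{transport}
A solution of $P(j,\lambda)$ satisfies $\dv(|f|^{3/2}X)\le0$ and
\begin{alignat*}{1}
\|f\|_*\le C\|g_4\|_\infty,\qquad \|\dv(fX)-(d-a)f\|_1\le Ce^{-j}\|g_4\|_\infty .
\end{alignat*}
\end{lemma}
\begin{proof}
Since $\dv X=-a$, the flow of $2X/a$ contracts the measure $a\,d\xi$ at the rate $2$. The total mass of this measure is the flux through $\Sigma$, which is bounded. Hence
\begin{alignat*}{1}
|\{s>t\}|\le C\int_{s>t}a\,d\xi\le Ce^{-2t}.
\end{alignat*}
By \eqref{sign}, $|f|\le e^s\|g_4\|_\infty$. This gives the bound on $\|f\|_*$. The error in \eqref{vort} comes from $\chi'$. It is supported in $j\le s\le j+1$ and bounded by $Cae^s\|g_4\|_\infty$, which gives the $L^1$ bound. Finally $\chi'\le0$, so
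\begin{alignat*}{1}
\dv\big(|f|^{3/2}X\big)\le\big(\tfrac32d-a\big)|f|^{3/2}\le0 .
\end{alignat*}
\end{proof}

Write $\curl m(X)=A(X)\nabla X$, so that $A(X)\nabla Y$ denotes $\curl(MY)$ with $M$ frozen at the value $Dm(X)$. For $x\in\overline{\cO}_\delta$ consider the linear operator
\begin{alignat}{1}
(\hat Y,l)\mapsto\big(\dv\hat Y,\ A(X)\nabla\hat Y,\ \hat Y\cdot e_r|_{\partial D}-l\big),\qquad l\in\R. \label{op}
\end{alignat}
For $q=3/2$ and $q=5/2$ it is an isomorphism from $W^{1,q}\times\R$ onto $L^q\times L^q\times W^{1-1/q,q}$, with uniformly bounded inverse. To see this at $x=0$, write $\hat Y=\nabla\varphi+\nabla^\perp\psi$. Then $\varphi$ solves a Neumann problem, whose solvability fixes $l$, and $\psi$ solves a uniformly elliptic Dirichlet problem with no zeroth order term. For other $x$ the operator is an $O(\delta)$ perturbation of this one. By interpolation the corresponding estimate holds in weak $L^2$, and by Schauder theory the operator is also invertible on $C^{1,\alpha}\times\R$.

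Let $\mathcal A$ be the annulus $\sigma/4\le r\le\sigma$ in $\bar D$, and put
\begin{alignat*}{1}
K=\|Y\|_4+\|\Lambda\|_4+|\eta|_{1,\alpha}+\lambda\|Q[\eta]\| .
\end{alignat*}

\begin{lemma}\label{elliptic}
A solution of $P(j,\lambda)$ satisfies $\|T(L)\|_8\le C$ and
\begin{alignat*}{1}
\|\nabla Y\|_*+\|\nabla\Lambda\|_*+\|f\|_*+\|(Y,\Lambda)\|_{C^{1,\alpha}(\mathcal A)}+\|f\|_{C^\alpha(\mathcal A)}+|\eta|_{2,\alpha}+|k|\le CK.
\end{alignat*}
\end{lemma}
\begin{proof}
We have $K\le C\delta$ and $|g_1|_{1,\alpha}+|g_3|_{1,\alpha}+|g_4|_{0,\alpha}\le CK$. The John--Nirenberg inequality gives $\|e^{|\Lambda|}\|_8\le C$ for small $\delta$. Since $|T'|\le T\le Ce^{|\Lambda|}$, we obtain $\|T(L)\|_8\le C$ and $\|T(L)\|_{W^{1,1}}\le C$. We also obtain
\begin{alignat*}{1}
\|a-\bar a\|_{8/3}+\|Tm-\bar\tau\bar m\|_{8/3}\le CK.
\end{alignat*}
Subtracting the equations of the state at rest turns \eqref{ell} into
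\begin{equation}\label{pert}
\begin{gathered}
\dv Y=\bar a-a,\qquad A(X)\nabla Y=(1-\mu)Rf-\big(A(X)-A(\bar X)\big)\nabla\bar X,\\
2\Delta\Lambda=-\dv\big(Tm-\bar\tau\bar m+fX^\perp\big).
\end{gathered}
\end{equation}
The weak $L^2$ bounds now follow from Lemma \ref{transport}, the estimate for \eqref{op}, and the estimate for the Dirichlet problem.

Consider next the region $r\ge\sigma/16$. There the radial component of $X$ is negative and bounded away from zero. The trajectories therefore come from $\Sigma$ and are uniformly Lipschitz graphs over $r$, and
\begin{alignat*}{1}
s\le C\int_{\sigma/16}^{\sigma}\sup_\theta T(L)\,dr\le C\|T(L)\|_{W^{1,1}}\le C.
\end{alignat*}
Hence $|f|\le CK$ there. Localized $W^{1,5/2}$ estimates for \eqref{pert} then bound $Y$ and $\Lambda$ by $CK$ in $C^\alpha$ on $r\ge\sigma/8$.

The field $e^{2s}X$ is divergence free. Its local stream function is a function of $\theta_0$, and the derivative of this function is the flux density through $\Sigma$, which is comparable to $1$ in size. So $|\nabla\theta_0|$ is comparable to $1$, and $(r,\theta_0)$ are uniformly bi-Lipschitz coordinates on $r\ge\sigma/8$. In these coordinates $s$ and the exponent in \eqref{fdef} are integrals in $r$ of functions bounded in $C^\alpha$. Thus $f$ is bounded by $CK$ in $C^\alpha$ on $r\ge\sigma/8$. Schauder estimates give the bound for $Y$ and $\Lambda$ on $\mathcal A$.

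We have not yet used the boundary condition for $Y\cdot e_\theta$. It says
\begin{alignat}{1}
c_2\eta'+k=Y\cdot e_\theta-\lambda J_jQ_2[\eta]. \label{eta}
\end{alignat}
The right side is bounded by $CK$ in $C^{1,\alpha}$. Its mean is $k$, and the remaining bounds follow.
\end{proof}

\begin{lemma}\label{apriori}
There are $\delta$, $j_0$ and $C$ such that for $j\ge j_0$ every solution of $P(j,\lambda)$ satisfies
\begin{alignat*}{1}
K\le C\lambda\eps,\qquad \|Y\|_\infty\le C\eps^{1/2}.
\end{alignat*}
Moreover, for $j\ge j_0$ the linearization of $P(j,0)$ at $x=0$ has only the zero solution.
\end{lemma}
\begin{proof}
Suppose the first bound fails. Then there is a sequence of solutions with $\delta\to0$, $j\to\infty$, $K>0$ and $\lambda\eps/K\to0$. By \eqref{Q} and Lemma \ref{elliptic},
\begin{alignat*}{1}
\lambda\|Q\|\le C(\lambda\eps+\delta K)=o(K).
\end{alignat*}
By Lemma \ref{elliptic} we can pass to a subsequence along which:
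\begin{itemize}
\item $(Y,\Lambda)/K$ converges weakly in $W^{1,3/2}$, strongly in $L^4$ and $C^1(\mathcal A)$, and almost everywhere;
\item $f/K$ converges weakly in $L^{3/2}$ and uniformly on $\mathcal A$;
\item $\eta/K$ converges in $C^2$, and $k/K$ converges.
\end{itemize}
The limit is not zero, since its norms $\|Y\|_4+\|\Lambda\|_4+|\eta|_{1,\alpha}$ add up to $1$.

The quotients $(a-\bar a)/K$ and $(Tm-\bar\tau\bar m)/K$ are bounded in $L^{8/3}$ and converge almost everywhere to their linearizations. Also $X\to\bar X$ uniformly and $d-a\to\bar d-\bar a$ in $L^4$. So we can pass to the limit in \eqref{pert}, in \eqref{bc} and, by Lemma \ref{transport}, in \eqref{vort}. The limit contradicts Lemma \ref{linear}.

Lemmas \ref{transport} and \ref{elliptic} hold, with the same proofs, for the linearization of $P(j,0)$, in which the coefficients and trajectories are those of the state at rest. So the same compactness argument shows that its kernel is trivial for large $j$.

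It remains to bound $\|Y\|_\infty$. On $\mathcal A$ we have $|Y|\le CK\le C\eps$. If $|\xi_0|<\sigma/4$, we apply Theorem \ref{osc} on the disc of radius $\eps$ about $\xi_0$, with $M=Dm(\bar X(\xi_0))$. On this disc
\begin{alignat*}{1}
|\curl(MX)-\curl m(X)|\le C\delta|\nabla X|,
\end{alignat*}
so the first hypothesis follows from \eqref{ell} for small $\delta$. The second is in Lemma \ref{transport}. The third holds with $H=C\eps^{1/2}$, by Lemma \ref{elliptic}. The mean of $X$ over the disc differs from $\bar X(\xi_0)$ by at most $C\eps+C\eps^{-1/2}\|Y\|_4\le C\eps^{1/2}$. Hence $|Y(\xi_0)|\le C\eps^{1/2}$.
\end{proof}

We fix $\delta$ from now on.

\begin{lemma}\label{crude}
For each $j$ there is $N_j$ such that all solutions of $P(j,\lambda)$ satisfy $\|x\|_{\mathcal B}<N_j$.
\end{lemma}
\begin{proof}
In this proof bounds may depend on $j$. Only interior estimates are needed. By \eqref{fdef}, $f$ is bounded. So $Y$ and $\Lambda$ are bounded in $W^{1,5/2}\subset C^\alpha$.

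The first order system for $Y$ in \eqref{pert} now has H\"older coefficients and a bounded right side, and $\Delta\Lambda$ is the divergence of a bounded field. By Campanato's estimates \cite{Ca}, $\nabla Y$ and $\nabla\Lambda$ are bounded in $BMO$ in the interior. Hence $2X/a$ is log-Lipschitz, and its flow for times up to $j+2$ is H\"older continuous with some exponent $\alpha'\in\,]0,\alpha]$ depending on $j$.

The flow is transversal to $\Sigma$, so \eqref{fdef} bounds $f$ in a H\"older norm. Schauder estimates then bound $Y$ and $\Lambda$ in $C^1$. Therefore $f$ is bounded in the Lipschitz norm, and $Y$ and $\Lambda$ in $C^{1,\alpha}$.
\end{proof}

\section{Existence; regularity}

\begin{lemma}\label{degree}
There is $\eps_0>0$ such that $P(j,1)$ has a solution whenever $\eps\le\eps_0$ and $j\ge j_0$.
\end{lemma}
\begin{proof}
Let $\cO=\cO_\delta\cap\{\|x\|_{\mathcal B}<N_j\}$. For $x\in\overline\cO$ we define $\mathcal T_\lambda x=(\hat Y,\hat\Lambda,\hat\eta,\hat k)$ as follows. Evaluate the domain, $g$, $f$, the coefficient $A(X)$ and the right sides of \eqref{pert} at $x$. Solve the resulting linear equations for $(\hat Y,l)$ and $\hat\Lambda$, with $\hat Y\cdot e_r-l=g_1$ and $\hat\Lambda=g_3$ on the boundary. Then determine $\hat\eta$ and $\hat k$ from
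\begin{alignat*}{1}
c_2\hat\eta'+\hat k=\hat Y\cdot e_\theta-\lambda J_jQ_2[\eta],\qquad \int_{S^1}(\hat\eta-\eta)\,d\theta=l .
\end{alignat*}
At a fixed point $l=0$, so the fixed points are exactly the solutions of $P(j,\lambda)$.

On $\overline\cO$ the coefficients and right sides of the linear problems are bounded in the Lipschitz norm. (For $\hat\Lambda$ we mean the field under the divergence.) The functions $g_1$, $g_3$ and $J_jQ_2$ are bounded in $C^{2,\alpha}$. All of these depend continuously on $(\lambda,x)$ in the supremum norm. By interpolation they are continuous and compact as maps into $C^\alpha$ and $C^{1,\alpha}$ respectively. Hence $(\lambda,x)\mapsto\mathcal T_\lambda x$ is continuous and compact.

By Lemmas \ref{elliptic} and \ref{apriori}, every fixed point has
\begin{alignat*}{1}
\|Y\|_\infty+\|\nabla\Lambda\|_*+|\eta|_{2,\alpha}\le C\eps^{1/2}.
\end{alignat*}
Choose $\eps_0$, independently of $j$, so that this is less than $\delta$. By Lemma \ref{crude} there is then no fixed point on $\partial\cO$. So the Leray--Schauder degree of $I-\mathcal T_\lambda$ on $\cO$ does not depend on $\lambda$.

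For $\lambda=0$ we have $K=0$, so the only fixed point is $x=0$. The map $\mathcal T_0$ is differentiable there. This needs checking only for $f$, which is $c_4\eta'(\theta_0)$ times a weight. As $x\to0$, the weight and $\theta_0$ stay bounded in the Lipschitz norm and converge uniformly to those of the state at rest, on a fixed annulus containing the support of $f$. So $f$ differs from its linearization by $o(\|x\|_{\mathcal B})$ in $C^\alpha$.

By Lemma \ref{apriori}, $I-\mathcal T_0'(0)$ is injective. The degree is therefore $\pm1$ (see \cite{De}), and $\mathcal T_1$ has a fixed point.
\end{proof}

\begin{theorem}\label{main}
Let $1<\gamma\le5/3$ and $\bar U_0=(\rho_0,-q_0e_r)$, with $\rho_0,q_0>0$. Choose units so that the radial solution has sound speed $1$ behind its shock $r=\sigma$. There are $\eps_0,C>0$ such that every Riemann datum $U_0$ with
\begin{alignat*}{1}
\eps:=\|U_0-\bar U_0\|_{C^3(S^1)}\le\eps_0
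\end{alignat*}
has a self-similar entropy solution $U(x/t)$ of \eqref{euler} with $U\in L^\infty\cap BV_{\rm loc}(\R^2)$. It has the following properties.
\begin{enumerate}
\item There is a single shock, the closed curve $r=\sigma+\eta(\theta)$, and $|\eta|_{2,\alpha}\le C\eps$.
\item Outside the shock, $U$ is the supersonic $C^2$ flow of Lemma \ref{outer}.
\item In the region $\Omega$ inside the shock, $\rho>0$ and $|w|/c\le\sigma+C\eps^{1/2}<1$ almost everywhere. Equality holds in \eqref{energy} there, and
\begin{alignat*}{1}
\|\nabla v\|_{L^{2,\infty}(\Omega)}+\|\nabla\log\rho\|_{L^{2,\infty}(\Omega)}\le C\eps .
\end{alignat*}
Moreover $U$ is $C^{1,\alpha}$ on $\overline\Omega\setminus D_{\sigma/4}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $\eps>0$. Take solutions of $P(j,1)$ and let $j\to\infty$. By Lemmas \ref{elliptic} and \ref{apriori} there is a subsequence along which:
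\begin{itemize}
\item $\eta_j\to\eta$ in $C^2$ and $k_j\to k$;
\item $(Y_j,\Lambda_j)$ converges weakly in $W^{1,3/2}$, almost everywhere, and in $C^1(\mathcal A)$;
\item $f_j$ converges weakly in $L^{3/2}$ and uniformly on $\mathcal A$.
\end{itemize}
The limit inherits the bounds of those lemmas. The $X_j$ are uniformly bounded and the $T(L_j)$ are bounded in $L^8$, so all coefficients converge strongly in $L^4$. With Lemma \ref{transport}, it follows that the limit solves \eqref{ell} and \eqref{vort} in $\Omega$. It satisfies \eqref{bc} with $g=G\eta+Q[\eta]$, which means
\begin{alignat*}{1}
X=X_\Sigma+ke_\theta,\qquad L=L_\Sigma,\qquad f=f_\Sigma\qquad\text{on }\Sigma .
\end{alignat*}

The product rule in \eqref{defect} is valid, because $T(L)\in W^{1,1}\cap L^8$ and $m\in W^{1,3/2}\cap L^\infty$. By \eqref{fsigma},
\begin{alignat*}{1}
Z\cdot\nu^\perp=T\big(m(X_\Sigma+ke_\theta)-m(X_\Sigma)\big)\cdot\nu^\perp+kf_\Sigma\,e_\theta\cdot\nu\qquad\text{on }\Sigma.
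\end{alignat*}
Since $Dm$ is positive definite and $\nu^\perp=e_\theta+O(\eps)$, this is $k$ times a positive function. Lemma \ref{hopf} gives $Z=0$, and hence $k=0$.

Next we remove the truncation in $T$. From $Z=0$ we get $X\cdot\nabla L\le0$. The function $\phi=\max(L-L_*,0)$ vanishes near $\Sigma$ and satisfies $\dv(\phi X)\le-a\phi$. Integrating over $\Omega$ gives $\phi=0$. So $L\le L_*$ and $T(L)=e^{-L}$.

We have now proved \eqref{c1}--\eqref{c3}. Define $w$, $h$ and $\rho$ by \eqref{phys}. They are bounded and belong to $W^{1,3/2}(\Omega)$. By Lemma \ref{crocco} they solve \eqref{cons}, with equality in \eqref{energy}. On $\Sigma$ they are joined to $U^+$ by a compressive shock. Thus $U(x/t)$ is an entropy solution for $t>0$. It converges boundedly to $U_0$ at every $x\ne0$ as $t\to0$.

The Mach number is a Lipschitz function of $X$ and equals $r$ for the state at rest, so its bound follows from $\|Y\|_\infty\le C\eps^{1/2}$. As functions of $(X,L)$, both $w$ and $\log\rho$ have bounded first and second derivatives on $L\le L_*$. Comparing with the state at rest gives
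\begin{alignat*}{1}
|\nabla v|+|\nabla\log\rho|\le C\big(|\nabla Y|+|\nabla\Lambda|+|Y|+|\Lambda|\big).
\end{alignat*}
This proves the weak $L^2$ estimate, and with it $U\in BV_{\rm loc}$.
\end{proof}

\section{Structure of flows}

Since $\log\rho\in W^{1,q}(\Omega)$ for every $q<2$, it has finite Lebesgue values outside a set of Hausdorff dimension zero. Any vacuum is confined to this set. The next theorem, which uses the identity of Serre \cite{S}, shows that singularities do occur in $\Omega$.

\begin{theorem}
There is a constant $C$ with the following property. If the initial velocity $v_0$ in Theorem \ref{main} satisfies
\begin{alignat*}{1}
\Big|\int_{S^1}v_0\cdot e_\theta\,d\theta\Big|>C\eps^2,
\end{alignat*}
then $U$ is not a $C^2$ flow with positive density on $\overline\Omega$.
\end{theorem}
\begin{proof}
Suppose it is. The curl of the second equation in \eqref{lamb} is $\dv(\omega w)+\omega=0$. With the mass equation this gives $\dv(\omega^2w/\rho)=0$. Since $w\cdot\nu<0$ on $\Sigma$, it follows that $\omega=0$ there. Integrating the tangential part of \eqref{lamb} along $\Sigma$ shows that $w$, and hence $v$, has zero circulation on $\Sigma$. The tangential velocity is continuous across the shock, so the same is true of the outer flow.

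Now let $V(r)$ be the angular mean of $v\cdot e_\theta$ in the outer flow. Averaging the angular component of the momentum equation and using Lemma \ref{outer}, we get
\begin{alignat*}{1}
-WV'+uV/r=O(\eps^2/r),
\end{alignat*}
with $u$ and $W$ as in Lemma \ref{radial}. So $V(\sigma)=c_*V(\infty)+O(\eps^2)$ with a fixed $c_*>0$. The outer vorticity and the area between $\Sigma$ and $\partial D$ are both $O(\eps)$. Hence the circulation on $\Sigma$ is $2\pi\sigma V(\sigma)+O(\eps^2)$. It follows that $V(\infty)=O(\eps^2)$, which contradicts the hypothesis if $C$ is large.
\end{proof}

The argument of this paper does not extend as it stands to the non-isentropic equations. There the entropy gradient adds a source term to \eqref{vort}, and the weak $L^2$ bound of Lemma \ref{transport} is lost.

\end{document}
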